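# The Wiener criterion for all Hörmander operators, and the sharp form of the method of stochastic characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Földes and Herzog gave sufficient conditions for the stochastic representation formula to solve a hypoelliptic boundary value problem classically. We replace them by necessary and sufficient conditions. The main step is a Wiener criterion of Evans–Gariepy type for every smooth operator $\sum X_i^2+X_0$ satisfying Hörmander's condition in dimension at least two, together with a boundary estimate of Maz'ya type. The proof uses no group structure, Gaussian bound or explicit fundamental solution.

## 1. Introduction

Let $X_0,\dots,X_m$ be smooth real vector fields on an open set $\Omega\subset\mathbb R^n$, and let
$$L=\sum_{i=1}^m X_i^2+X_0 .$$
The generator of every Itô equation with smooth coefficients has this form. *Hörmander's condition* holds at a point if $X_0,\dots,X_m$ and their iterated brackets span $\mathbb R^n$ there.

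Let $\xi$ be the diffusion generated by $L$, with explosion time $\mathfrak e$. Let $U$ be open with $\overline U\subset\Omega$, and put $\tau=\inf\{t>0:\xi_t\notin U\}\wedge\mathfrak e$. The candidate solution of
$$Lu=-f\ \text{ in }U,\qquad u=\varphi\ \text{ on }\partial U \tag{1.1}$$
is
$$u(x)=\mathbb E_x\Big[\int_0^\tau f(\xi_t)\,dt+\varphi(\xi_\tau)\mathbf 1_{\{\tau<\mathfrak e\}}\Big]. \tag{1.2}$$

### Previous results

Földes and Herzog [FH, §6, Corollary 6.9] prove that (1.2) solves (1.1) classically under the following hypotheses:

- the parabolic Hörmander condition, non-explosion, and $\tau<\infty$ almost surely;
- local boundedness of the expectations in $U$;
- two uniform integrability conditions and a tightness condition at the boundary;
- immediate exit from $\overline U$ at every boundary point.

They note that the last hypothesis can be hard to check.

For the Laplacian, Wiener's criterion [W] decides where boundary values are attained, and Maz'ya [M] made it quantitative. For the heat equation, the criterion uses capacities of level sets of the fundamental solution. Its necessity is due to Lanconelli [La] and its sufficiency to Evans and Gariepy [EG]. It was extended to uniformly parabolic operators with regular coefficients [GL, FGL] and to heat operators on Heisenberg and H-type groups [GS, R]. Stationary sums of squares were treated in [NS].

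For wider hypoelliptic classes, the available results include cone conditions [Ko], iterated-logarithm tests [CFH], and necessary and sufficient capacity series that do not match [LTU]. There are also Landis-type characterizations by potentials of wider shells [KLT, TU], and a classification of boundary points of smooth domains for a kinetic process [A].

The strongest results I know of are recent:

- Garofalo [G] proved the Evans–Gariepy criterion for the Kolmogorov operators $\operatorname{tr}(Q\nabla^2)+\langle Bx,\nabla\rangle-\partial_t$, using their explicit Gaussian kernel. He also announces a freezing theorem for variable diffusion coefficients in that class.
- Kim [K] proved a quantitative Evans–Gariepy criterion for the heat equation.
- Jung, Kim and Lee [JKL] obtained endpoint and quantitative tests for uniformly parabolic equations from two-sided Gaussian bounds.

### New results

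Suppose Hörmander's condition holds at $x_0\in\partial U$. Fix a sufficiently small Euclidean ball $D$ centred at $x_0$, and let $D_0$ be the concentric ball of half the radius. For compact $K\subset\overline{D_0}$, define
$$\operatorname{cap}K=\sup\{\mu(K):\ \mu\ge0,\ \operatorname{supp}\mu\subset K,\ Lv=-\mu\text{ in }D\text{ for some }0\le v\le1\}.$$
This is comparable to the usual capacity defined by a global kernel (Remark 7).

Let $\Gamma$ be any distribution on $D$ with $L^*\Gamma=-\delta_{x_0}$. One exists by Lemma 5, and it is smooth off $x_0$. Set $\Gamma(x_0)=+\infty$ and
$$A_t=\{z\in\overline{D_0}\setminus U:\ \Gamma(z)\ge t\}.$$

The control distance $d(x,y)$ is the infimum of the $r>0$ for which $x$ and $y$ are joined in unit time by a path with velocity $r^2\alpha_0X_0+r\sum_{i\ge1}\alpha_iX_i$, where $\sum_{i\ge0}\alpha_i(t)^2<1$. Write
$$B_r=\{d(x_0,\cdot)<r\},\qquad \overline B_r=\{d(x_0,\cdot)\le r\},\qquad \Gamma^*(r)=\sup_{\overline{D_0}\setminus B_r}\Gamma .$$

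**Theorem 1.** *Let $n\ge2$, and let Hörmander's condition hold at $x_0\in\partial U$. The following are equivalent.*

*(a) For $f=0$ and every bounded continuous $\varphi$, we have $u(x)\to\varphi(x_0)$ as $U\ni x\to x_0$.*

*(b) $\mathbb P_{x_0}(\tau=0)=1$.*

*(c) $\displaystyle\int_1^\infty\operatorname{cap}(A_t)\,dt=\infty$.*

*(d) For some, equivalently every, $q>1$,*
$$\sum_{k\ge1}q^k\operatorname{cap}\Big(\{z\in\overline{D_0}\setminus U:\ q^k\le\Gamma(z)\le q^{k+1}\}\cup\{x_0\}\Big)=\infty .$$

*Moreover, there are $c,C,r_0>0$, independent of $U$, such that for $0<r<R\le r_0$ and $x\in U\cap\overline B_r$,*
$$\mathbb P_x(\xi\text{ leaves }B_R\text{ strictly before }\tau)\le C\exp\Big(-c\int_{\Gamma^*(R)}^{\Gamma^*(r)}\operatorname{cap}(A_t)\,dt\Big). \tag{1.3}$$

For $f=0$ and $|\varphi|\le1$, it follows that $|u(x)-\varphi(x_0)|$ is at most $\operatorname{osc}_{\partial U\cap\overline B_R}\varphi$ plus twice the right side of (1.3).

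**Theorem 2.** *Let Hörmander's condition hold in $U$, let $f\in C^\infty(U)$, and let $\varphi$ be Borel. Suppose that (1.2), with $|f|$ and $|\varphi|$ in place of $f$ and $\varphi$, is finite on a dense subset of $U$.*

*(i) Then (1.2) converges absolutely at every point of $U$, $u\in C^\infty(U)$, and $Lu=-f$.*

*(ii) Let $x_0\in\partial U$. Suppose either that the hypotheses of Theorem 1 and condition (c) hold, or that $\xi$ started at $x_0$ leaves $\overline U$ immediately. Let $f$ be bounded near $x_0$ and $\varphi$ continuous at $x_0$. Then $u(x)\to\varphi(x_0)$ as $U\ni x\to x_0$ if and only if $u$ is bounded near $x_0$.*

**Corollary 3.** *Let $n\ge2$, let $U$ be bounded, and let Hörmander's condition hold on $\overline U$. The following are equivalent.*

1. *Problem (1.1) has a solution in $C^2(U)\cap C(\overline U)$ for every bounded $f\in C^\infty(U)$ and every $\varphi\in C(\partial U)$.*
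2. *$\mathbb P_x(\tau<\infty)=1$ for all $x\in U$, and (c) holds at every boundary point.*

*In that case the solution is unique and equals (1.2).*

Theorem 2 contains the existence theorem of [FH]. Non-explosion, finiteness of $\tau$ and tightness are dropped, and the bracket condition is weakened. Uniform integrability is replaced by a necessary condition, and so is immediate exit wherever Hörmander's condition holds.

Theorem 1 contains the criteria of [EG, GS, G]. It also covers heat operators on all Carnot groups and sub-Riemannian manifolds, and nonlinear drifts such as $\partial_x^2+x^2\partial_y-\partial_t$. It even covers points where the diffusion matrix vanishes. It requires smooth coefficients, so it does not contain the results for rough coefficients.

The new ingredient is Proposition 9, which takes the place of the strong Harnack inequality of [EG, G]. The second-moment approach to Wiener tests is classical; see [L], and [Uc] for a probabilistic treatment of the heat equation.

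## 2. Local estimates

### 2.1 A compact model

Wherever some $X_i$, $0\le i\le m$, is nonzero, there is a polynomial $p$ of degree at most two with $Lp\ge1$ nearby. We take $D$ so small that, near $\overline D$, such a $p$ exists and Hörmander's condition holds.

Embed a neighbourhood of $\overline D$ in a flat torus $M$. Multiply the $X_i$ by a cutoff equal to $1$ near $\overline D$. Choose a smooth $\omega\ge0$ on $M$ with zero set $\overline D$, and add $\omega\partial_1,\dots,\omega\partial_n$ to the list of squared fields. The resulting operator, still called $L$, satisfies Hörmander's condition on $M$.

Choose a smooth $\psi\ge1$ equal to a constant minus $p$ near $\overline D$. For large $N$, the operator
$$\mathcal L=L-N\omega$$
satisfies $\mathcal L\psi\le-1$ on $M$.

In Sections 2–5, $\xi$ denotes the diffusion on $M$ killed at rate $N\omega$. It agrees in law with the original process until it leaves $D$, and the small balls $B_r$ are unchanged. By Dynkin's formula, its lifetime $\zeta$ satisfies $\mathbb E_x\zeta\le\psi(x)$. All functions vanish at the cemetery state.

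Let $P_t$ be the semigroup and $G=\int_0^\infty P_t\,dt$. For compact $K$ and open $V$, put
$$T_K=\inf\{t\ge0:\xi_t\in K\},\qquad \tau_V=\inf\{t\ge0:\xi_t\notin V\}\le\zeta .$$
Control balls are written $B(x,r)$, and $|\cdot|$ is Lebesgue measure. Constants $c,C>0$ depend only on the model.

### 2.2 Two cited theorems

**Hörmander's theorem** [H; see also FH, §2]. Let $P=\sum Y_i^2+Y_0+b$ have smooth coefficients and satisfy Hörmander's condition. Then $P$ is hypoelliptic. On each relatively compact open set there is $\epsilon>0$ such that
$$\|\chi_1v\|_{H^{\sigma+\epsilon}}\le C\big(\|\chi_2Pv\|_{H^\sigma}+\|\chi_2v\|_{H^\sigma}\big) \tag{2.1}$$
whenever the right side is finite. Here $\sigma\in\mathbb R$, the $\chi_j$ are test functions with $\chi_2=1$ near $\operatorname{supp}\chi_1$, and $C$ does not depend on $v$.

By iteration, interior $C^k$ norms of solutions of $Pv=0$ are bounded by their $L^1$ norm. The theorem applies to $\mathcal L$ and to
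$$\mathcal L^*=\sum X_i^2-X_0+2\sum(\operatorname{div}X_i)X_i+\mathcal L^*1 .$$

**The scaling theorem** ([NSW]; in this form, [S1, §§3.3 and 3.5] and [S2, Theorem 4.13]). The distance $d$ is a metric inducing the topology of $M$, and $|B(x,2r)|\le C|B(x,r)|$. Let $\mathbb B_s$ be the Euclidean ball of radius $s$ about $0$. There is $\eta\in(0,1)$ such that, for all $x$ and all small $r$, there is a smooth embedding $\Phi=\Phi_{x,r}:\mathbb B_1\to M$ with the following properties, uniformly in $x$ and $r$:

- $\Phi(0)=x$ and $B(x,\eta r)\subset\Phi(\mathbb B_{1/2})\subset\Phi(\mathbb B_1)\subset B(x,r)$.
- $|\det D\Phi|\asymp|B(x,r)|$.
- The fields $Y_0=\Phi^*(r^2X_0)$ and $Y_i=\Phi^*(rX_i)$ are bounded in every $C^k$. At each point, some $n$ of these fields and their brackets of bounded length have determinant bounded away from zero.

### 2.3 Consequences

**Lemma 4.** *There are $r_*>0$ and $Q\ge1$ such that the following hold for $x\in M$ and $0<s\le r\le r_*$.*

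*(i) $|B(x,s)|\ge c(s/r)^Q|B(x,r)|$ and $|B(x,r)|\ge cr^Q$.*

*(ii) Let $\mathcal Lv=0$ or $\mathcal L^*v=0$ in $B(x,r)$, and let $\bar v$ be the average of $|v|$ over this ball. Then*
$$|v(x)|\le C\bar v,\qquad |v(z)-v(x)|\le C\,\frac{d(x,z)}r\,\bar v\quad\text{if }d(x,z)<\eta r .$$

*(iii) $\mathbb E_y\tau_{B(x,r)}\le Cr^2$ for all $y$.*

*(iv) There is a smooth $0\le\chi\le1$, equal to $1$ on $\overline B(x,r)$ and supported in $B(x,Cr)$, with $|\mathcal L^*\chi|\le Cr^{-2}$.*

*Proof.* Part (i) follows from doubling.

Pull back $r^2\mathcal L$ and $r^2\mathcal L^*$ by the maps $\Phi_{x,r}$. For a fixed smooth function $b$, the functions $b\circ\Phi_{x,r}$ are bounded in every $C^k$, because their iterated derivatives along the $Y_i$ are bounded. So we obtain a family of operators whose fields and zeroth-order terms are bounded in $C^\infty$. Every limit of this family satisfies Hörmander's condition. Transporting a fixed cutoff by $\Phi_{x,2r/\eta}$ proves (iv).

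For (ii), we first show that
$$\|v\|_{C^1(\mathbb B_{1/2})}\le C\|v\|_{L^1(\mathbb B_1)} \tag{2.2}$$
for solutions, uniformly over the family. This is well known, but it can be deduced from (2.1) as follows.

If it fails, there are operators $P_k$ in the family and solutions $v_k$ with $\|v_k\|_{L^1}=1$ and $\|v_k\|_{C^1(\mathbb B_{1/2})}\ge e^k$. Let $\mathbf Y_k$ be the tuple consisting of the fields and zeroth-order term of $P_k$. After passing to a subsequence, we may assume $\|\mathbf Y_k-\mathbf Y_\infty\|_{C^k(\mathbb B_{9/10})}\le2^{-k}$.

Fix $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. The standard interpolation
$$\mathbf Y(s)=\mathbf Y_\infty+\sum_k\vartheta\big(10k^2(s-1/k)\big)(\mathbf Y_k-\mathbf Y_\infty)$$
is jointly smooth. If $P(s)$ is the associated operator, then $P(s)+\partial_s^2$ satisfies Hörmander's condition near $\overline{\mathbb B}_{4/5}\times\{0\}$. With $\vartheta_k(s)=\vartheta(20k^2(s-1/k))$, we have
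$$(P(s)+\partial_s^2)(v_k\vartheta_k)=v_k\vartheta_k'' .$$

Up to constants, $\|w\otimes h\|_{H^\sigma}$ lies between $\|w\|_{H^\sigma}\|h\|_{H^{-|\sigma|}}$ and $\|w\|_{H^\sigma}\|h\|_{H^{|\sigma|}}$. Hence (2.1), applied to this single operator, gives
$$\|\chi_1v_k\|_{H^{\sigma+\epsilon}}\le Ck^C\|\chi_2v_k\|_{H^\sigma}$$
for large $k$. Finitely many iterations give $\|v_k\|_{C^1(\mathbb B_{1/2})}\le Ck^C$, a contradiction. This proves (2.2).

By (2.2), on $B(x,\eta r)$ we have $|v|+r\sum_{i\ge1}|X_iv|+r^2|X_0v|\le C\bar v$. Integrating along control paths proves (ii).

For (iii), the fields $Y_i(0)$ cannot all vanish in any limit of the family. By compactness, there are polynomials $p$ of degree at most two, with uniformly bounded coefficients, such that $(\sum Y_i^2+Y_0)p\ge1$ on a fixed ball $\mathbb B_{s_0}$. Since the $Y_i$ are bounded, $\Phi(\mathbb B_{s_0})\supset B(x,cr)$. Apply Dynkin's formula for the unkilled process to $r^2p\circ\Phi^{-1}$, and then replace $r$ by $r/c$. ∎

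## 3. Potentials and capacity

For bounded Borel $v$, we have
$$t^{-1}(P_tv-v)\longrightarrow\mathcal Lv\quad\text{in distributions as }t\downarrow0. \tag{3.1}$$
Indeed, the adjoint $P_t^*$ is the Feynman–Kac semigroup of $\mathcal L^*$, and $t^{-1}(P_t^*\chi-\chi)\to\mathcal L^*\chi$ uniformly for smooth $\chi$.

**Lemma 5.**

*(i) The measure $G(x,\cdot)$ has a density $g_x$. It is smooth off $x$, and $\mathcal L^*g_x=-\delta_x$.*

*(ii) Let $V$ be open, $\beta\ge0$, $f\in C^\infty(M)$, and $H$ bounded and Borel. Then*
$$v(x)=\mathbb E_x\Big[\int_0^{\tau_V}e^{-\beta t}f(\xi_t)\,dt+e^{-\beta\tau_V}H(\xi_{\tau_V})\Big]$$
*is smooth in $V$, and $(\beta-\mathcal L)v=f$ there.*

*(iii) There is a smooth $\pi>0$ with $\mathcal L^*\pi=-1$ and $\int Gf=\int\pi f$ for bounded Borel $f$.*

*(iv) If $h\ge0$ is continuous on $\overline V$ and $\mathcal L^*h=0$ in $V$, then $h\le C\max_{\partial V}h$.*

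*Proof.* (i) Dynkin's formula gives $\mathcal L^*G(x,\cdot)=-\delta_x$, so the measure is smooth off $x$. Since $\delta_x\in H^\sigma$ for all $\sigma<-n/2$, estimate (2.1) puts $G(x,\cdot)$ in $H^{-\sigma'}$ for some $0\le\sigma'<n/2$. Bumps of height one shrinking to $x$ tend to zero in $H^{\sigma'}$. Hence there is no atom at $x$.

(ii) Locally uniformly in $V$, we have $\mathbb P_x(\tau_V\le t,\ \tau_V<\zeta)=O(t^2)$. The Markov property therefore gives $t^{-1}(P_tv-v)\to\beta v-f$ locally uniformly in $V$. By (3.1) and hypoellipticity, $v$ agrees almost everywhere in $V$ with a smooth solution $\tilde v$. Extend $\tilde v$ by $v$ outside $V$.

By (i), the resolvent $\alpha\int_0^\infty e^{-\alpha t}P_t\,dt$ takes the same value on $v$ and $\tilde v$ at every point. Letting $\alpha\to\infty$ shows that $v=\tilde v$ throughout $V$.

(iii) The measure $\pi=\int G(x,\cdot)\,dx$ satisfies $\mathcal L^*\pi=-1$, so it is smooth and nonnegative. At a zero of $\pi$ we would have $\mathcal L^*\pi\ge0$. Hence $\pi>0$.

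(iv) Suppose $h/\pi$ has a positive maximum $s$ at a point of $V$. There $h-s\pi$ has maximum zero, so $\mathcal L^*(h-s\pi)\le0$. But $\mathcal L^*(h-s\pi)=s>0$. Thus we may take $C=\max\pi/\min\pi$. ∎

Write $g=g_{x_0}$, with $g(x_0)=+\infty$. For compact $K$ and $\beta\ge0$, put
$$u_K^\beta(x)=\mathbb E_x[e^{-\beta T_K};\,T_K<\infty],\qquad \mu_K^\beta=(\beta-\mathcal L)u_K^\beta .$$
We omit $\beta$ when it is zero. Since $e^{-\beta t}P_tu_K^\beta\le u_K^\beta$, (3.1) shows that $\mu_K^\beta$ is a nonnegative measure. By Lemma 5(ii), it is supported in $K$. Testing against the cutoff of Lemma 4(iv) gives
$$\mu_K^\beta(M)\le C(\beta+r^{-2})|B(x,r)|\qquad\text{if }K\subset\overline B(x,r),\ r\le r_*. \tag{3.2}$$

The identity $\langle\mathcal Lv,h\rangle=\langle v,\mathcal L^*h\rangle$ holds for distributions on $M$ with disjoint singular supports. Hence
$$u_K^\beta(x_0)+\beta\int u_K^\beta\,g=\int g\,d\mu_K^\beta\qquad\text{if }x_0\notin K. \tag{3.3}$$

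Define
$$\mathcal C(K)=\int_Mu_K=\int\pi\,d\mu_K\asymp\mu_K(M).$$
The first expression shows that $\mathcal C$ is monotone and countably subadditive on compact sets. By (3.3),
$$c\,(\min_Kg)\,\mathcal C(K)\le u_K(x_0)\le C\,(\max_Kg)\,\mathcal C(K)\qquad\text{if }x_0\notin K. \tag{3.4}$$

If $K$ and $F$ are disjoint compact sets and $x_0\notin K$, then also
$$\mathbb E_{x_0}[u_F(\xi_{T_K});\,T_K<\infty]\le C\,(\max_Kg)\,\mathcal C(F). \tag{3.5}$$
To see this, let $\nu$ be the hitting distribution of $K$ from $x_0$, and let $h=\nu G$. Then $\mathcal L^*h=-\nu$, and $h\le g$ by the strong Markov property. Apply Lemma 5(iv) outside shrinking closed neighbourhoods of $K$. This gives $h\le C\max_Kg$ on $F$. Finally, $\int u_F\,d\nu=\int h\,d\mu_F$, which proves (3.5).

**Lemma 6.** *For compact $K\subset\overline{D_0}$, we have $\operatorname{cap}K\asymp\mathcal C(K)$.*

*Proof.* The pair $(u_K,\mu_K)$ is admissible in the definition of $\operatorname{cap}$, which gives one inequality.

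Conversely, let $(v,\mu)$ be admissible. Fix $\chi\in C_c^\infty(D)$ equal to $1$ near $\overline{D_0}$. By interior estimates, $f=[L,\chi]v$ is smooth and $|f|\le C$. Thus $w=\chi v+Gf$ is smooth off $K$, with $|w|\le C$ and $\mathcal Lw=-\mu$.

Dynkin's formula gives $|w|\le Cu_{K'}$ for every compact neighbourhood $K'$ of $K$. In terms of the unkilled process,
$$u_{K'}(x)=\mathbb E_x\exp\Big(-N\int_0^{T_{K'}}\omega(\xi_t)\,dt\Big),$$
so $u_{K'}\downarrow u_K$ as $K'\downarrow K$. Therefore $\mu(K)=-\int w\,\mathcal L^*1\le C\,\mathcal C(K)$. ∎

**Remark 7.** Suppose the original operator has a nonnegative lower semicontinuous fundamental kernel $\Gamma(x,z)$. Suppose that, uniformly for $z\in\overline{D_0}$, it is integrable in $x$ over $D$ and bounded outside each neighbourhood of $\overline{D_0}$. This holds for the heat and Kolmogorov kernels. Then the usual capacity
$$\sup\{\mu(K):\ \mu\ge0,\ \operatorname{supp}\mu\subset K,\ \Gamma\mu\le1\}$$
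is comparable to $\operatorname{cap}K$.

One inequality is immediate. For the other, let $(v,\mu)$ be admissible. Then $\mu(K)\le C$, so $\Gamma\mu-v$ is a solution in $D$ with bounded $L^1$ norm. Interior estimates and lower semicontinuity give $\Gamma\mu\le C$ everywhere.

## 4. The Green function near its pole

In Sections 4–6 we assume $n\ge2$. Put $\gamma(r)=\max_{M\setminus B_r}g$.

**Lemma 8.**

*(i) $\gamma(r)\to\infty$ as $r\to0$.*

*(ii) For small $r$, we have $\gamma(r)\le C\gamma(2r)$ and $\gamma(r)\,\mathcal C(\overline B_r)\le C$.*

*(iii) $\mathcal C(\{g\ge t\})\le C/t$ for $t>0$.*

*(iv) From any starting point, $\xi$ almost surely does not visit $x_0$ at positive times.*

*Proof.* (i) Otherwise $g$ is bounded off $x_0$, and $|\chi(x_0)|\le C\|\mathcal L\chi\|_{L^1}$ for all smooth $\chi$. Rescaling in Euclidean coordinates gives
$$|\chi(0)|\le Cr^{n-2}\big(\|L_0\chi\|_{L^1}+o(1)\big)\qquad(r\to0)$$
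for every $\chi\in C_c^\infty(\mathbb R^n)$. Here $L_0$ is the second-order part of $L$ frozen at $x_0$. This is impossible for $n\ge3$.

For $n=2$, a linear change of variables makes $L_0$ equal to $0$, $\partial_1^2$ or $\Delta$. In the first two cases, test with $\chi(x_1,jx_2)$. In the third, test with $\vartheta(j^{-1}\log|x|)$, where $\vartheta$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. In each case the value at $0$ is fixed, while the $L^1$ norm of the image under $L_0$ is $O(1/j)$. This is a contradiction.

(ii) Let $\bar g(r)$ be the average of $g$ over $B_r$. We prove three inequalities:
$$\gamma(r)\le C\bar g(2r),\qquad 1\le C\gamma(r)\,\mathcal C(\overline B_r),\qquad \bar g(r)\,\mathcal C(\overline B_r)\le C. \tag{4.1}$$
They give $\gamma(r)\le C/\mathcal C(\overline B_{2r})\le C\gamma(2r)$, which implies (ii).

If $d(x_0,z)=r$, then Lemma 4(ii) on $B(z,r)$ gives $g(z)\le C\bar g(2r)$. Lemma 5(iv) now yields the first inequality.

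From $x_0$, the process hits the sphere $\{d(x_0,\cdot)=r\}$ almost surely, since there is no killing in $D$. So (3.4) yields the second.

For the third, put $v=G\mathbf 1_{B_r}$ and $S=\sup_Mv$. By the strong Markov property, $S=\sup_{\overline B_r}v$. Since $v(x_0)=|B_r|\bar g(r)$, it suffices to show
$$S\,\mathcal C(\overline B_r)\le C|B_r|. \tag{4.2}$$

For $\kappa>1/\eta$, the function $h(x)=\mathbb E_xv(\xi_{\tau_{B_{\kappa r}}})$ solves $\mathcal Lh=0$ in $B_{\kappa r}$. It satisfies $0\le h\le S$ and $0\le v-h\le C\kappa^2r^2$. By Lemma 4(ii), a fixed large $\kappa$ gives
$$\operatorname{osc}_{\overline B_r}v\le S/4+C_1r^2 .$$
If $S\le4C_1r^2$, then (4.2) follows from (3.2). Otherwise $v\ge S/2$ on $\overline B_r$, and the strong Markov property gives $v\ge\frac S2u_{\overline B_r}$ on $M$. Integrating and using $\int v=\int_{B_r}\pi$ gives (4.2).

(iii) By (3.4), $\mathcal C(\{g\ge t\}\setminus B_s)\le C/t$. By (i) and (ii), $\mathcal C(\overline B_s)\to0$ as $s\to0$.

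(iv) We have $\mathcal C(\{x_0\})=0$, so $u_{\{x_0\}}=0$ almost everywhere. By Lemma 5(i), $Gu_{\{x_0\}}=0$ everywhere. The nonincreasing function
$$t\mapsto P_tu_{\{x_0\}}(x)=\mathbb P_x(\xi\text{ visits }x_0\text{ at some time}\ge t)$$
therefore vanishes for all $t>0$. ∎

## 5. The main hitting estimate

The next proposition says that a set where $g$ is small is hardly easier to hit from a point where $g$ is large than from the pole. It requires no information about the shape of the level sets.

**Proposition 9.** *Let $\theta=1/(2Q+6)$. If $\lambda\ge1$, $F\subset\{g\le\lambda\}$ is compact, $y\ne x_0$ and $g(y)>0$, then*
$$u_F(y)\le u_F(x_0)+C\Big(\frac\lambda{g(y)}\Big)^\theta .$$

*Proof.* Put $\varepsilon=\lambda/g(y)$. We may assume that $F\ne\emptyset$ and that $\varepsilon$ is less than a small fixed constant. Set
$$\rho=d(y,x_0),\qquad \delta=d(y,F)>0,\qquad \kappa=\varepsilon^{-1/(2Q+2)},\qquad R=\kappa\rho .$$
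Since $g\in L^1(M)$, Lemma 4(i) and (ii) give
$$\varepsilon^{-1}\le g(y)\le C\min(\rho,r_*)^{-Q}.$$
Hence $\rho\le C\varepsilon^{1/Q}$. We may therefore assume $2R\le r_*$ and $\kappa>1/\eta$. In this proof, $\sigma_r$ denotes the exit time from $B(y,r)$.

*Step 1: the averages of $g$ around $y$ grow.* We claim that
$$\int_{B(y,s)}g\ \ge\ c\,\frac s\delta\,g(y)\,|B(y,s)|\qquad(0<s\le\rho). \tag{5.1}$$
Note that $\mathcal L^*g=0$ in $B(y,s)$. If $\delta\ge\eta s$, the claim follows from the first estimate in Lemma 4(ii). If $\delta<\eta s$, choose $z\in F$ with $d(y,z)=\delta$. Then $g(y)-g(z)\ge g(y)/2$, and the claim follows from the second estimate.

*Step 2: one scale.* Fix $0<r\le R$ and let $a=\mathbb P_y(\sigma_r\le T_F<\sigma_{2r})$. We claim that
$$a^{Q+3}\le C\varepsilon^{1/2}\,\delta/r. \tag{5.2}$$
Assume $a>0$, and define
$$v(x)=\mathbb P_x\big(\xi_t\in F\text{ for some }t\in[\sigma_r,\sigma_{2r})\big).$$
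By the strong Markov property and Lemma 5(ii), $\mathcal Lv=0$ in $B(y,r)$. Also $0\le v\le1$ and $v(y)\ge a$. By Lemma 4(ii), there is a fixed $c_1\in(0,1)$ such that $v\ge a/2$ on $B(y,c_1ar)$.

Let $F'=F\cap\overline B(y,2r)$ and $t=C_2r^2/a$. By Lemma 4(iii), we can fix $C_2\ge1$ so that $\mathbb P_x(\sigma_{2r}>t)\le a/4$ for all $x$. Then $\mathbb P_x(T_{F'}\le t)\ge a/4$ on $B(y,c_1ar)$. With $\beta=1/t\le r^{-2}$, this gives
$$u_{F'}^\beta\ge\frac a{4e}\quad\text{on }B(y,c_1ar).$$

On the other hand, (3.3) and (3.2) give
$$\beta\int u_{F'}^\beta\,g\le\int g\,d\mu_{F'}^\beta\le\lambda\,\mu_{F'}^\beta(M)\le C\lambda r^{-2}|B(y,r)|.$$
Combining the last two displays,
$$a^2\int_{B(y,c_1ar)}g\le C\lambda|B(y,r)|.$$

Now take $s=c_1ar/\kappa$. Then $s\le\rho$ and $s\le c_1ar$. By (5.1) and Lemma 4(i),
$$\int_{B(y,s)}g\ge c\Big(\frac a\kappa\Big)^{Q+1}\frac r\delta\,g(y)\,|B(y,r)|.$$
Hence $a^{Q+3}\le C\varepsilon\kappa^{Q+1}\delta/r$. Since $\kappa^{Q+1}=\varepsilon^{-1/2}$, this is (5.2).

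*Step 3: summing over scales.* We always have $T_F\ge\sigma_\delta$. Apply (5.2) at the radii $r=2^j\delta\le R$, $j\ge0$. This gives
$$\mathbb P_y(T_F<\sigma_R)\le C\varepsilon^\theta\sum_{j\ge0}2^{-j/(Q+3)}\le C\varepsilon^\theta .$$

*Step 4: moving to the pole.* The function $h(x)=\mathbb E_xu_F(\xi_{\sigma_R})$ solves $\mathcal Lh=0$ in $B(y,R)$, and $0\le h\le u_F\le1$. Lemma 4(ii) gives $h(y)\le h(x_0)+C/\kappa$. Therefore
$$u_F(y)\le\mathbb P_y(T_F<\sigma_R)+h(y)\le u_F(x_0)+C\varepsilon^\theta .\qquad∎$$

**Proposition 10.** *Let $I$ be a finite set of nonnegative integers, and let $F_k\subset\{2^k\le g\le2^{k+1}\}$ be compact for $k\in I$. Then*
$$\mathbb P_{x_0}\Big(\xi\text{ never hits }\bigcup_{k\in I}F_k\Big)\le\frac C{\sum_{k\in I}2^k\,\mathcal C(F_k)} .$$

*Proof.* Keep the parity class of indices that carries at least half the sum. The $F_k$ are then disjoint. Write $T_k=T_{F_k}$ and $p_k=\mathbb P_{x_0}(T_k<\infty)$. By (3.4), $p_k\asymp2^k\mathcal C(F_k)$.

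Let $l<k$. The strong Markov property and Proposition 9 give
$$\mathbb P_{x_0}(T_k<T_l<\infty)\le p_k\big(p_l+C2^{-\theta(k-l)}\big).$$
For the opposite order, (3.5) gives
$$\mathbb P_{x_0}(T_l<T_k<\infty)\le C2^l\,\mathcal C(F_k)\le C2^{-(k-l)}p_k .$$
So the covariance of $\mathbf 1_{\{T_k<\infty\}}$ and $\mathbf 1_{\{T_l<\infty\}}$ is at most $C2^{-\theta(k-l)}p_k$.

The number $Z$ of sets hit therefore satisfies $\operatorname{Var}Z\le C\,\mathbb EZ$. Chebyshev's inequality gives $\mathbb P(Z=0)\le C/\mathbb EZ$. ∎

## 6. Proof of Theorem 1

Let $A=\overline{D_0}\setminus U$. Choose $r_0$ so small that $\overline B_{r_0}\subset D_0$, $\gamma(r_0)\ge1$, and Lemmas 4 and 8 apply for $r\le r_0$. For $0<r\le R\le r_0$, define
$$J(r,R)=\int_{\gamma(R)}^{\gamma(r)}\mathcal C(A\cap\{g\ge t\})\,dt .$$
By Lemma 8,
$$J(r,R)\le C\log\frac{\gamma(r)}{\gamma(R)}\le C\log\frac{2R}r. \tag{6.1}$$

**Step 1: reduction to $g$ and $\mathcal C$.** By hypoellipticity, $\Gamma-g$ is smooth in $D$. It is therefore bounded on $\overline{D_0}$, say by $b_0$. Thus
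$$A\cap\{g\ge t+b_0\}\subset A_t\subset A\cap\{g\ge t-b_0\}.$$
After decreasing $r_0$, we also have $|\Gamma^*(r)-\gamma(r)|\le b_0$ for $r\le r_0$. All the capacities involved are bounded, so Lemma 6 gives
$$\int_{\Gamma^*(R)}^{\Gamma^*(r)}\operatorname{cap}(A_t)\,dt\le CJ(r,R)+C. \tag{6.2}$$
It also shows that (c) is equivalent to
$$\int_1^\infty\mathcal C(A\cap\{g\ge t\})\,dt=\infty. \tag{6.3}$$

If $E_k$ is the $k$-th set in (d), then
$$\mathcal C(E_k)\le\mathcal C(A_{q^k})\le\sum_{j\ge k}\mathcal C(E_j).$$
Multiplying by $q^k$ and summing shows that (c) and (d) are equivalent.

**Step 2: one block.** We claim that there is $\Lambda$, independent of $U$, such that $J(r,R)\ge\Lambda$ implies
$$\mathbb P_x\big(\xi\text{ hits }A\setminus\{x_0\}\text{ before }\tau_{B_R}\big)\ge\tfrac12\qquad(x\in\overline B_r). \tag{6.4}$$

Let $\kappa>1/\eta$ be a large constant and put $s=\kappa r$. Let $j$ be the least integer with $2^j\ge\kappa\gamma(R)$. If $\Lambda$ is large in terms of $\kappa$, then (6.1) and Lemma 8(ii) give $s<R$ and $2^j\le\gamma(s)$. For $k\ge j$ with $2^k\le\gamma(s)$, put
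$$F_k=\big(A\cap\{2^k\le g\le2^{k+1}\}\big)\setminus B_s,\qquad F=\bigcup_kF_k .$$
These are compact subsets of $B_R\setminus B_s$.

For $t\ge2^j$, the set $A\cap\{g\ge t\}$ is covered by $\overline B_s$ and those $F_k$ with $2^{k+1}>t$. By Lemma 8, the intervals $[\gamma(R),2^j]$ and $[\gamma(s),\gamma(r)]$ contribute at most a constant $C_\kappa$ to $J(r,R)$. Hence
$$J(r,R)\le C_\kappa+\gamma(s)\,\mathcal C(\overline B_s)+\sum_k2^{k+1}\mathcal C(F_k).$$
The middle term is bounded by Lemma 8(ii). So Proposition 10 gives $u_F(x_0)\ge3/4$ if $\Lambda$ is large in terms of $\kappa$.

Let $w(x)=\mathbb P_x(T_F<\tau_{B_R})$. By (3.5) with $K=M\setminus B_R$, and by Lemma 8(iii),
$$u_F(x_0)-w(x_0)\le C\gamma(R)\,\mathcal C(F)\le C\gamma(R)2^{-j}\le C/\kappa .$$
Since $\mathcal Lw=0$ in $B_s$, Lemma 4(ii) gives $|w(x)-w(x_0)|\le C/\kappa$ on $\overline B_r$. Choosing first $\kappa$ and then $\Lambda$ proves (6.4).

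**Step 3: iteration.** Put $\rho_0=r$. Let $\rho_{i+1}$ be the smallest number $2^l\rho_i\le R$, $l\ge1$, with $J(\rho_i,2^l\rho_i)\ge\Lambda$. Suppose the construction stops at $\rho_\ell$. Additivity of $J$ and (6.1) give $J(r,R)\le(\ell+1)(\Lambda+C)$.

Apply (6.4) and the strong Markov property at the successive exit times from the balls $B_{\rho_i}$. For $x\in\overline B_r$, we obtain
$$\mathbb P_x\big(\xi\text{ does not hit }A\setminus\{x_0\}\text{ before }\tau_{B_R}\big)\le2^{-\ell}\le Ce^{-cJ(r,R)}. \tag{6.5}$$
This event has the same probability for the original process. Together with (6.2), this proves (1.3).

**Step 4: (c) implies (a) and (b).** Under (6.3), $J(r,R)\to\infty$ as $r\to0$ for each fixed $R$. So (6.5) gives $\mathbb P_x(\tau_{B_R}<\tau)\to0$ as $U\ni x\to x_0$, which implies (a).

Taking $x=x_0$ in (6.5) and letting $r\to0$ gives $\tau\le\tau_{B_R}$ almost surely, for every $R\le r_0$. Since $\mathbb E_{x_0}\tau_{B_R}\le CR^2$, (b) follows.

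**Step 5: if (c) fails, so do (a) and (b).** Fix $j\ge0$. The set $(A\cap\overline B_r)\setminus\{x_0\}$ is covered by $\overline B_r\cap\{g\le2^j\}$ and the sets $A\cap\{2^k\le g\le2^{k+1}\}$, $k\ge j$. Remove $B_s$ from each of these sets, apply (3.4), and let $s\to0$. This gives
$$\mathbb P_{x_0}\big(\xi\text{ hits }(A\cap\overline B_r)\setminus\{x_0\}\big)\le C2^j\mathcal C(\overline B_r)+C\sum_{k\ge j}2^k\mathcal C(A\cap\{g\ge2^k\}).$$
The right side tends to zero if we let $r\to0$ and then $j\to\infty$. With Lemma 8(iv), this yields $\mathbb P_{x_0}(\tau=0)=0$. So (b) fails.

Now consider the original process. It also never visits $x_0$ at a positive time. Indeed, any such visit is preceded by a rational time from which the path stays in $D$ until the visit, so Lemma 8(iv) applies.

Take $f=0$ and $\varphi(z)=e^{-|z-x_0|^2}$. Then
$$a:=\mathbb E_{x_0}[\varphi(\xi_\tau);\,\tau<\mathfrak e]<1.$$
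By the Markov property, $\mathbb E_{x_0}[u(\xi_t);\,t<\tau]\le a$ for every $t>0$. If (a) held, the left side would tend to $1$ as $t\to0$. So (a) fails. ∎

## 7. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2(i).** Let $u^*$ be (1.2) with $|f|$ and $|\varphi|$ in place of $f$ and $\varphi$. Fix $z_0\in U$. Construct the model of Section 2.1 at $z_0$, with $\overline D\subset U$, and put $V=D_0$. The strong Markov property gives
$$u^*(x)=\mathbb E_x\int_0^{\tau_V}|f|(\xi_t)\,dt+h(x),\qquad h(x)=\mathbb E_xu^*(\xi_{\tau_V}),$$
for $x\in V$. The first term is bounded, and $h$ is finite on a dense subset of $V$. We show that $h$ is bounded near $z_0$, by adapting Bony's resolvent argument ([B]; see also [FH, §5]).

Let $\mathcal R\psi(y)=\mathbb E_y\int_0^{\tau_V}e^{-t}\psi(\xi_t)\,dt$. By Lemma 5(i), this kernel has a density $\varrho(y,\cdot)$, of mass at most one. By Dynkin's formula, $(1-L^*)\varrho(y,\cdot)=0$ in $V\setminus\{y\}$. So $\varrho(y,\cdot)$ is bounded in $C^1$ near $z_0$, uniformly for $y$ away from $z_0$.

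Let $\psi_j\ge0$ be a smooth approximate identity at $z_0$, and put $v_j=\mathcal R\psi_j$. By Lemma 5, $v_j$ is smooth in $V$, $(1-L)v_j=\psi_j$, and $\|v_j\|_{L^1}\le C$. Moreover, $v_j\to\varrho(\cdot,z_0)$ locally uniformly on $V\setminus\{z_0\}$. So $\varrho(\cdot,z_0)$ is continuous there.

This function is not identically zero. Since some $X_i(z_0)\neq0$, we can choose $\chi\in C_c^\infty(V)$ with $\chi(z_0)=1$ and $(1-L^*)\chi(z_0)=0$. If $\varrho(\cdot,z_0)$ vanished on $V\setminus\{z_0\}$, we would get
$$1=\lim_j\int\psi_j\chi=\lim_j\int v_j\,(1-L^*)\chi=0 .$$

Hence there is $y\ne z_0$ with $h(y)<\infty$ and $\varrho(y,\cdot)\ge c>0$ near $z_0$. The Markov property gives $h(y)\ge\mathcal Rh(y)$, so $h$ is integrable near $z_0$. By Lemma 5(ii), $h$ is the increasing limit of the solutions $\mathbb E_x[(u^*\wedge j)(\xi_{\tau_V})]$. Interior estimates now bound $h$ near $z_0$.

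Since $z_0$ was arbitrary, $u^*$ is locally bounded in $U$. Thus $u$ is well defined and locally bounded, and
$$u(x)=\mathbb E_x\Big[\int_0^{\tau_V}f(\xi_t)\,dt+u(\xi_{\tau_V})\Big]\qquad(x\in V).$$
Lemma 5(ii) shows that $u$ is smooth and $Lu=-f$. ∎

**Proof of Theorem 2(ii).** Let $V$ be a small Euclidean ball centred at $x_0$. Under either hypothesis,
$$\mathbb P_x(\tau_V<\tau)\to0\qquad\text{as }U\ni x\to x_0. \tag{7.1}$$
Under the first, this follows from (6.5). Under the second, cut off the coefficients outside a neighbourhood of $\overline V$, so that $x\mapsto\mathbb P_x$ is weakly continuous. The paths that enter $\mathbb R^n\setminus\overline U$ before leaving $V$ form an open set of $\mathbb P_{x_0}$-probability one. This gives (7.1).

In both cases some $X_i(x_0)\ne0$. So there is a smooth $p$ with $Lp\ge1$ near $x_0$, and $\mathbb E_x\tau_V\le\operatorname{osc}_Vp$ for small $V$.

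The strong Markov property gives
$$u(x)=\mathbb E_x\Big[\int_0^{\tau\wedge\tau_V}f(\xi_t)\,dt+\varphi(\xi_\tau)\mathbf 1_{\{\tau\le\tau_V\}}+u(\xi_{\tau_V})\mathbf 1_{\{\tau_V<\tau\}}\Big].$$
If $u$ is bounded near $x_0$, then for small $V$, (7.1) yields
$$\limsup_{U\ni x\to x_0}|u(x)-\varphi(x_0)|\le\sup_{U\cap V}|f|\,\operatorname{osc}_Vp+\operatorname{osc}_{\partial U\cap\overline V}\varphi .$$
The right side tends to zero as $V$ shrinks. The converse is immediate. ∎

**Proof of Corollary 3.** Since $\overline U$ is compact in $\Omega$, the process cannot explode before leaving $U$.

Assume (1), and let $v$ be a solution for $f=1$ and $\varphi=0$. Dynkin's formula on an exhaustion of $U$ gives $\mathbb E_x\tau\le2\|v\|_\infty$. The same formula and dominated convergence then show that every solution with bounded $f$ equals (1.2). This proves uniqueness. It also proves (a) at every boundary point, so (2) follows from Theorem 1.

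Assume (2). The function $v(x)=\mathbb E_xe^{-\tau}$ is positive in $U$, and it is continuous by Lemma 5(ii). By (7.1) and the bound on $\mathbb E_x\tau_V$, it tends to $1$ at every boundary point. Hence $\inf_Uv>0$, and so $\sup_U\mathbb P_x(\tau>t_0)<1$ for some $t_0$.

The Markov property now gives $\sup_U\mathbb E_x\tau<\infty$. Thus (1.2) converges absolutely and is bounded. Theorem 2 shows that it solves (1.1). ∎
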